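# The Phase Transition of the Interacting Bose Gas above Four Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the continuum Bose gas in dimension $d\ge5$ with a repulsive finite-range pair potential acting between all particles. We prove that its limiting free energy is not twice differentiable at a finite critical density. This holds for every such potential at all sufficiently low temperatures, and at any fixed temperature if the potential is weak. We also determine the critical behaviour: the susceptibility diverges with exponent $1$, and the critical reduced density matrix is asymptotic to a multiple of $|x|^{2-d}$. The proof combines a lace expansion with a bound on the two-point function that is uniform over all repulsive external fields. This bound takes the place of correlation inequalities.

## 1. Introduction and main results

### 1.1. Background.

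The free energy of the ideal Bose gas in $d\ge3$ is singular at a finite density. It is an old question whether the singularity survives a repulsive pair interaction. In the Feynman–Kac picture, the gas is an ensemble of Brownian cycles, cut into legs of duration $\beta$, any two of which repel.

Bolthausen, König and Mukherjee [BKM] retained only the repulsion within each cycle. For that simplified model they proved that the free energy is non-analytic if $d\ge5$ and the interaction is weak. Here we restore the interactions between different cycles, so that the model is the quantum gas itself.

### 1.2. The Model.

Let $v\colon\mathbb R^d\to[0,\infty)$ be radial, continuous and compactly supported, with $v(0)>0$. For a cube $\Lambda$, let $Z_N(\beta,\Lambda)$ be the trace of $e^{-\beta\mathcal H_N}$ over symmetric functions, where

$$\mathcal H_N=-\frac12\sum_{i=1}^N\Delta_i+\sum_{i<j}v(x_i-x_j)$$

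with Dirichlet boundary conditions. The free energy and the pressure,

$$\mathfrak f(\rho)=-\lim_{\Lambda\uparrow\mathbb R^d,\ N/|\Lambda|\to\rho}\frac{\log Z_N}{|\Lambda|},\qquad P(t)=\lim_{\Lambda\uparrow\mathbb R^d}\frac1{|\Lambda|}\log\sum_{N\ge0}e^{tN}Z_N,$$

exist, are convex, and satisfy $\mathfrak f(\rho)=\sup_t(t\rho-P(t))$ [R, §3.5]. We write $\gamma_{z,\Lambda}(x,y)$ for the one-particle reduced density matrix of the grand-canonical state with fugacity $z=e^t$.

Measuring lengths in units of $\sqrt\beta$ replaces $\beta$ by $1$ and $v(x)$ by $\beta v(\sqrt\beta x)$. We use these units throughout and put

$$\alpha=\int v(x)\,dx .$$

In the original units, $\alpha=\beta^{1-d/2}\int v$.

### 1.3. Our Purpose.

We want to locate a singularity of $\mathfrak f$ and to describe the gas up to and at that point. In [BKM] the partition function factorizes over cycles, and each cycle is purely self-repellent. Both properties fail for the true gas. A path pushes the other cycles away, which attracts it to its own past, and near the critical point this attraction has long range. Our main task is to control it.

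### 1.4. Main Results.

Fix $d\ge5$ and $R>0$. In both theorems, $v$ vanishes outside the ball of radius $R$ and $\alpha\le\alpha_0$. The positive constants $\alpha_0,c,C$ depend only on $d$ and $R$.

**Theorem 1.1 (Phase transition).** *There are $t_c\in\mathbb R$ and $\rho_c\in(0,\infty)$ such that, for all $\delta>0$,*

$$P(t_c-\delta)\le P(t_c)-\rho_c\delta+C\delta^2,\qquad P(t_c+\delta)\ge P(t_c)+\rho_c\delta+\frac{\delta^2}{4\alpha},\tag{1.1}$$

*and, for all $\varepsilon\in(0,\rho_c)$,*

$$\mathfrak f(\rho_c-\varepsilon)\ge\mathfrak f(\rho_c)-t_c\varepsilon+c\varepsilon^2,\qquad\mathfrak f(\rho_c+\varepsilon)\le\mathfrak f(\rho_c)+t_c\varepsilon+\alpha\varepsilon^2.\tag{1.2}$$

*In particular, $P$ is not twice differentiable at $t_c$, and $\mathfrak f$ is not twice differentiable at $\rho_c$.*

**Theorem 1.2 (Critical behaviour).** *Put $z_c=e^{t_c}$. For $z\le z_c$ the limit $\gamma_z(x-y)=\lim_\Lambda\gamma_{z,\Lambda}(x,y)$ exists, and the following hold.*

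1. *$\gamma_z(x)\le C(1+|x|)^{2-d}$.*
2. *For $z<z_c$, $\gamma_z$ decays exponentially, and $\chi(z)=1+\int\gamma_z$ satisfies*
$$\frac c{z_c-z}\le\chi(z)\le\frac C{z_c-z}.$$
3. *$|x|^{d-2}\gamma_{z_c}(x)$ converges to a positive constant as $|x|\to\infty$.*
4. *$z_c=1+O(\alpha^{1/6})$ and $\rho_c=\gamma_{z_c}(0)=(2\pi)^{-d/2}\zeta(d/2)+O(\alpha^{1/6})$.*

No smallness of $\sup v$ is assumed. In the original units, the theorems therefore apply to **every** potential as in Section 1.2 once $\beta$ is large. They also apply to small multiples of $v$ at fixed $\beta$, which is the regime of [BKM].

Section 2 discusses related work, and Section 3 sets up the path representation. Theorem 1.2 is proved in Section 4, subject to two lemmas established in Sections 6 and 7. Theorem 1.1 is proved in Section 5. Section 8 contains technical estimates.

## 2. Background and Discussion

### 2.1. The Interacting Bose Gas.

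The representation by Brownian cycles is developed in [G]. It leads to variational formulas for the free energy [ACK, K]. Reflection positivity gives condensation of hard-core lattice bosons at half filling [KLS], and macroscopic loops in related lattice models [QT]. The recent preprint [O] obtains a positive condensate fraction for dilute hard spheres in $d=3$ at some positive temperature.

We know of no earlier proof of a singularity of the free energy, or of a critical exponent, at the condensation threshold of a continuum Bose gas with a fixed short-range repulsive potential.

### 2.2. Lace Expansion.

The method originates in [BS]. It was extended to the Ising model in [S], and to one- and two-component $|\varphi|^4$ models in [BHH]; see [DMPS] for a different route to mean-field behaviour. The applications to spin systems use correlation inequalities or the switching lemma. Walks with a weak short-range self-attraction are treated in [U, HH].

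From [BHH] we take the idea of expanding a walk whose weight is a ratio of partition functions. There, Griffiths' inequality shows that the past of the walk can only decrease its two-point function. We have no such inequality for the Bose gas.

Our new ingredient, Lemma 4.2, is an approximate substitute. We bound the depletion of the gas near an arbitrary obstacle by a capacity, and show that a path is killed by the obstacle before it can profit from the depletion. One step is in the spirit of the reversed Simon–Lieb inequality of [DP], and another resembles Khasminskii's lemma. The deconvolution in Section 6 is that of [BHK], as adapted in [BKM].

### 2.3. Limits of the Results.

Above $t_c$ we prove only the lower bound in (1.1). We do not prove off-diagonal long-range order there, nor that the density is right-continuous at $t_c$. Our method does not reach $d\le4$, and it does not settle the low-dimensional conjecture of [BKM].

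## 3. Paths in the Gas

### 3.1. Some Notation.

A *leg* is a continuous map $f\colon[0,1]\to\mathbb R^d$. A *path* $\omega=(\omega_1,\dots,\omega_k)$ is a sequence of $k=|\omega|$ consecutive legs. Under $\mathbb P_x$, Brownian motion starts at $x$ and has legs $B_1,B_2,\dots$; if only one leg occurs, we call it $f$.

Let $\varphi_k$ be the heat kernel at time $k$, with $\varphi=\varphi_1$ and $\varphi_0=\delta_0$. Let $\mu^{(k)}_{x,y}$ be the bridge measure with $k$ legs and mass $\varphi_k(x-y)$. Square brackets denote integration. Put

$$\mathbb M=\int dx\,\mathbb P_x,\qquad\mathbb M^\circ=\int dx\,\mu^{(1)}_{x,x},\qquad\mathcal L=\sum_{k\ge1}\int dx\,\mu^{(k)}_{x,x},$$

$$\langle x\rangle=1+|x|,\qquad g(x)=\langle x\rangle^{2-d},\qquad p(x)=e^{-|x|},\qquad\theta(f)=e^{\max_s|f(s)-f(0)|}.$$

We write $g_y=g(\cdot-y)$, $p_y=p(\cdot-y)$ and $\tilde g(x,du)=\delta_x(du)+g(x-u)\,du$. The free Green function $G_\circ=\sum_{k\ge1}\varphi_k$ is comparable to $g$. For each $n$ we have $\mu^{(1)}_{x,y}[\theta^n]\le C_np(x-y)^2$.

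Since $d\ge5$, the function $g^2$ is integrable, and

$$g(x)g(y)\le g(x+y),\qquad g*g(x)\le C\langle x\rangle^{4-d},\qquad g^2*g^2\le Cg^2,\tag{3.1}$$

$$\int g(x-u)^2g_y(u)g_{y'}(u)\,du\le Cg_y(x)g_{y'}(x),\tag{3.2}$$

$$\int g(x-u)g_y(u)g_{y'}(u)\,du\le Cg_{y'}(x).\tag{3.3}$$

Here (3.2) follows from (3.1) by Cauchy–Schwarz. For (3.3), note that one of $|x-u|$ and $|u-y'|$ is at least $|x-y'|/2$.

Call $F\ge0$ *tempered* if $F(x)\le\langle x-y\rangle^{3d}F(y)$ for all $x,y$. Then $F(f(s))\le C\theta(f)F(f(0))$.

Let $V(f,h)=\int_0^1v(f(s)-h(s))\,ds$ and $\bar V=\min(V,1)$. Then

$$V(f,h)>0\quad\Longrightarrow\quad1\le C\theta(f)\theta(h)\,p(f(0)-h(0)).\tag{3.4}$$

For tempered $F$, integration over the starting point of $f$ gives

$$\mathbb M\big[V(f,h)\theta(f)^nF(f(0))\big]\le C_n\alpha\,\theta(h)F(h(0)).\tag{3.5}$$

### 3.2. Weights in an External Field.

A *field* is a functional $U(f)=\int_0^1\psi(s,f(s))\,ds$ with measurable density $\psi$ taking values in $[0,\infty]$. It is *confined* to a compact set $\Lamb$ if $\psi=\infty$ off that set. Examples of fields are constants, $V_h=V(\cdot,h)$, and the field $U_\Lambda$ with density $\infty\cdot1_{\Lambda^c}$.

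For a finite family $\omega$ of legs, put $V_\omega=\sum_{h\in\omega}V_h$ and $U(\omega)=\sum_{f\in\omega}U(f)$. Let $H(\omega)$ be the sum of $V$ over unordered pairs of its legs. For a field $A$, put $\kappa_A=1-e^{-A}$.

We always take $z\le2$. For confined $U$, let

$$\Xi_U=\sum_{n\ge0}\frac1{n!}\int e^{-U(\eta)-H(\eta)}\prod_{i=1}^n\frac{z^{|\eta^i|}}{|\eta^i|}\mathcal L(d\eta^i),\qquad\eta=\eta^1\cup\dots\cup\eta^n.$$

Since $v(0)>0$, any $N$ legs in $\Lambda$ have energy at least $c_{v,\Lambda}N^2-C_vN$. Hence $\Xi_U$ is entire in $z$. Define

$$b_U(f)=\frac{\Xi_{U+V_f}}{\Xi_U}\le1,\qquad a_U(f)=ze^{-U(f)}b_U(f)\le2,\qquad w_U(\omega)=z^{|\omega|}e^{-U(\omega)-H(\omega)}\frac{\Xi_{U+V_\omega}}{\Xi_U}.$$

Then $w_U(f)=a_U(f)$, and

$$w_U(\omega\cup\omega')=w_U(\omega)\,w_{U+V_\omega}(\omega').\tag{3.6}$$

The two-point function is $G_U(x,y)=\sum_{k\ge1}\mu^{(k)}_{x,y}[w_U]$. We also view it as an operator and put $\tilde G_UF=F+G_UF$. The Feynman–Kac formula [G] gives

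$$\sum_Nz^NZ_N=\Xi_{U_\Lambda},\qquad\gamma_{z,\Lambda}=G_{U_\Lambda}.$$

Differentiating $\log\Xi_{U+rV_f}$ in $r$, and using cyclic invariance, gives

$$-\log b_U(f)=\int_0^1\mathcal L\big[V(f,\omega_1)\,w_{U+rV_f}(\omega)\big]\,dr.\tag{3.7}$$

For a path with $k$ legs, put $V_j=V_{\omega_{\le j}}$ and $T_j=w_U(\omega_{\le j})e^{-A(\omega_{\le j})}$. By (3.6) we have three telescoping identities:

$$w_U(\omega)=T_k+\sum_{j=1}^kT_{j-1}\,\big(\kappa_Aa_{U+V_{j-1}}\big)(\omega_j)\,w_{U+V_j}(\omega_{>j}),\tag{3.8}$$

$$w_{U+A}(\omega)=T_k+\sum_{j=1}^kT_{j-1}\,\big(a_{U+A+V_{j-1}}-e^{-A}a_{U+V_{j-1}}\big)(\omega_j)\,w_{U+A+V_j}(\omega_{>j}),\tag{3.9}$$

$$w_{U+A}(\omega)=w_U(\omega)+\sum_{j=1}^kw_{U+A}(\omega_{<j})\big(a_{U+A+V_{j-1}}-a_{U+V_{j-1}}\big)(\omega_j)\,w_{U+V_j}(\omega_{>j}).\tag{3.10}$$

### 3.3. Linear Response.

Let $\mathcal U$ be the class of all confined fields or, where we say so, of those confined to a fixed $\Lambda$. Consider the hypothesis

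$$G_U(x,y)\le Kg(x-y)\qquad\text{for all }U\in\mathcal U\text{ and all }x,y.\tag{H$_K$}$$

When it is assumed, constants may also depend on $K$, and $\alpha$ is small in terms of them.

**Marking rule.** Fix some marked legs of a path, each of which has weight at most $2$. Integrate the stretches between them, from the last to the first. By (3.6), each stretch contributes a kernel $\tilde G_{U'}\le C\tilde g$, however $U'$ depends on the earlier legs. This applies equally to the summands of (3.8)–(3.10) when $\omega_j$ is marked.

Since $g\le CG_\circ$, the integral of a nonnegative function of $n$ marked legs, summed over the marks, is at most $C^{n+1}$ times its value for free Brownian motion. We may also stop early and keep the exact weight of an initial stretch. For example, one mark gives

$$\sum_kk\,\mu^{(k)}_{x,y}[w_U]\le C\langle x-y\rangle^{4-d}.\tag{3.11}$$

For a field $A$, let $D_A$ be the field with density

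$$q_A(s,x)=\sup_{U\in\mathcal U}\Big|\mathcal L\big[v(x-\omega_1(s))\,(w_{U+A}-w_U)(\omega)\big]\Big|.$$

This is a supremum of continuous functions, hence measurable. By (3.7),

$$|b_{U+A}-b_U|\le|\log b_{U+A}-\log b_U|\le D_A.\tag{3.12}$$

**Lemma 3.1.** *Assume* (H$_K$).

1. *$-\log b_U\le C\alpha$ and $q_A\le C\alpha$.*
2. *Let $\Phi$ be the convolution of $g^2$ with a measure. If $\kappa_A(f)\le\theta(f)\Phi(f(0))$ for all $f$, then $q_A(s,\cdot)\le C\alpha\Phi$.*
3. *$\int_0^1\!\int q_{V_h}(s,x)\,dx\,ds\le C\alpha^2$ for every leg $h$.*

*Proof.* Part 1 follows from the marking rule, since $\mathcal L[v(x-\omega_1(s))]=\alpha G_\circ(0)$. By (3.10), (3.12) and the marking rule,

$$q_A(s,x)\le C\,\mathcal L\Big[v(x-\omega_1(s))\sum_j(\kappa_A+D_A)(\omega_j)\Big].\tag{3.13}$$

The function $\Phi$ is tempered. Integrating first over translations of the cycle, we get

$$\mathcal L\Big[v(x-\omega_1(s))\sum_j\theta(\omega_j)\Phi(\omega_j(0))\Big]\le C\alpha(\Phi+g^2*\Phi)(x)\le C\alpha\Phi(x).$$

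This also holds for constant $\Phi$. Iterating (3.13) from $q_A\le C\alpha$ therefore gives $q_A\le C\alpha\Phi+(C\alpha)^n$ for all $n$. This proves part 2.

By (3.4), part 2 applies to $A=V_h$ with $\Phi=C\theta(h)g_{h(0)}^2$. So the integral $I$ in part 3 is finite. Integrating (3.13), with $\kappa_A\le V_h$, gives $I\le C\alpha(\alpha+I)\sum_kk\varphi_k(0)$. This proves part 3. ∎

We use part 2 for three choices of $A$. First, $A=V_h$ gives

$$|a_{U+V_h}(f)-a_U(f)|\le2\bar V(f,h)+C\alpha\,\theta(f)\theta(h)\,g(f(0)-h(0))^2.\tag{3.14}$$

Second, adding a constant field is the same as lowering $t=\log z$. Hence

$$|\partial_t\log b_U(f)|\le C\alpha.\tag{3.15}$$

Third, suppose that $\mathcal U$ consists of all confined fields. If $\Lambda$ contains the ball of radius $r$, we may take $A=U_\Lambda$ and $\Phi=Cg^2*1_{\{|x|>r\}}$. This $\Phi$ tends to zero locally uniformly as $r\to\infty$. So for *every* field $U$, the limit

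$$b_U=\lim_{\Lambda\uparrow\mathbb R^d}b_{U+U_\Lambda}$$

exists, uniformly over bounded sets of legs and independently of the exhausting sets.

This defines $a_U$, $w_U$ and $G_U$ in infinite volume. By (3.11), $G_{U+U_\Lambda}\to G_U$. The identities (3.6) and (3.8)–(3.10), and the bounds above on $a_U$, $b_U$ and $G_U$, pass to the limit. The weight $w_0$ is invariant under Euclidean motions, and $\gamma_z(x-y)=G_0(x,y)$. We abbreviate $G_0(x)=G_0(0,x)$.

## 4. Proof of Theorem 1.2: Estimates on the Green Function

### 4.1. The Main Lemmas.

Put $S_\lambda=\sum_{k\ge0}\lambda^k\varphi_k$ and $\|F\|=\int|F|+\sup_x\langle x\rangle^d|F(x)|$. Splitting a convolution according to which argument is longer gives

$$\|F*F'\|\le C\|F\|\|F'\|,\qquad|F|*g\le C\|F\|g.\tag{4.1}$$

**Lemma 4.1.** *Assume* (H$_K$). *There is a radial function $\Pi$ with*

$$\tilde G_0=\delta_0+\Pi*\tilde G_0,\qquad|\Pi-z\varphi|\le C\alpha^{1/6}g^3.$$

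*If $\lambda:=\int\Pi$ lies in $[0,1]$, then $\tilde G_0=(\delta_0+\Sigma)*S_\lambda$ with $\|\Sigma\|\le C\alpha^{1/6}$.*

We say that (B$_K$) holds at $z$ if (H$_K$) holds, $\chi=\chi(z)<\infty$, and

$$\tilde G_Ug_y\le K\chi\,g_y\qquad\text{for all fields }U\text{ and all }y.$$

In that case, integrating the first identity of Lemma 4.1 gives

$$\lambda=1-1/\chi,\qquad|z-\lambda|\le C\alpha^{1/6}.\tag{4.2}$$

**Lemma 4.2.** *There is $K_0=K_0(d)$ such that the following holds for every $K$, if $\alpha$ is small enough. For $z\in[\frac12,2]$,* (B$_K$) *implies* (B$_{K_0}$), *and also*

$$\sum_{k\ge0}e^{-mk}\,\mathbb E_0[w_0(B_1,\dots,B_k)]\le C/m,\qquad m\in(0,1].\tag{4.3}$$

For a field $A$, define $G^A_U$ and $\tilde G^A_U$ using the weight $w_U(\omega)e^{-A(\omega)}$. Thus $A$ kills the path but does not act on the gas.

Call $\Psi\ge0$ *excessive* if $\nu[\Psi]\le\Psi(x)$ whenever the measure $\nu$ satisfies $\nu[g_y]\le g_y(x)$ for all $y$. Each $g_y$ is excessive. Taking $\nu=g(x-x')\delta_{x'}$ shows that excessive functions are tempered.

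**Lemma 4.3.** *Suppose that $\tilde G^A_Ug_y\le Tg_y$ and $\tilde G^A_UF\le\Psi$ for all $U$ and $y$, where $F\ge0$ and $\Psi$ is excessive. Let $0\le\delta T\le\frac12$. If the weight of each path is multiplied by $(1+\delta)^{|\omega|}$, the second bound holds with $2\Psi$.*

*Proof.* Expand $(1+\delta)^{|\omega|}$ over sets of legs, and cut the path after each chosen leg. By (3.6), the sets of size $n$ contribute at most $(\delta T)^n\Psi$. ∎

### 4.2. Proof of Theorem 1.2, Assuming Lemmas 4.1 and 4.2.

For $z\le\frac12$ we have $w_U\le2^{-|\omega|}$, so (B$_{K_0}$) holds after enlarging $K_0$. Bounding the weight of the last leg by $2$ always gives

$$G_U(x,y)\le2\tilde G_U[\varphi(\cdot-y)](x).\tag{4.4}$$

Suppose that (B$_{K_0}$) holds at $z\ge\frac12$. By (4.2), $z\le\frac32$. We claim that (B$_{K_0}$) holds on $I=[z,z+\varepsilon/\chi(z)]$, for a small $\varepsilon=\varepsilon(d)$.

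Fix $\Lambda$. Let $K_\Lambda(z')$ be the best constant in (H$_K$) at fugacity $z'$, for fields confined to $\Lambda$. This is a continuous function of $z'$. Indeed, $G_U$ vanishes off $\Lambda\times\Lambda$ and is a ratio of two power series. The denominator is at least $1$, and the coefficients of both series are dominated by those of one entire function, uniformly in $U,x,y$.

Let $K_1$ be a large multiple of $K_0$. As long as $K_\Lambda\le K_1$ on $[z,z']$, (3.15) gives

$$(z'/z)^{|\omega|/2}\,w_U^{z}(\omega)\le w_U^{z'}(\omega)\le(z'/z)^{2|\omega|}\,w_U^{z}(\omega).\tag{4.5}$$

Lemma 4.3 with $A=0$ and $T=K_0\chi(z)$, together with (4.4), then gives $K_\Lambda(z')\le K_1/2$. By continuity, (H$_{K_1}$) and (4.5) hold throughout $I$, for every $\Lambda$.

Lemma 4.3 also gives $\tilde G_Ug_y\le2K_0\chi(z)g_y$ at $z'$. Letting $y\to\infty$ shows that $\chi(z')<\infty$, and (4.5) shows that $\chi(z)\le\chi(z')$. So (B$_{K_1}$) holds at $z'$, and Lemma 4.2 proves the claim.

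Define

$$z_c=\sup\{z\colon\text{(B}_{K_0}\text{) holds on }(0,z]\}.$$

The claim gives $\chi(z)\ge\varepsilon/(z_c-z)$ for $\frac12\le z<z_c$. By (4.2), $z_c=1+O(\alpha^{1/6})$. By continuity in each $\Lambda$, (H$_{K_0}$) holds at $z_c$. This proves the existence of $\gamma_z$ and part 1.

Now (4.5) holds for all $z\le z'\le z_c$, and so (4.3) extends to $z_c$. Taking $m=\frac12\log(z_c/z)$ gives the upper bound on $\chi(z)$ for $z\ge\frac12$. For smaller $z$ both bounds are trivial.

For $z<z_c$, the paths from $0$ to $x$ with $k\ge|x|/2$ legs have total weight at most $Ce^{-m|x|/2}$. The others have total weight at most $\sum_{k<|x|/2}2^k\varphi_k(x)$, which also decays exponentially. This proves part 2.

By (4.5), the integrands defining $\Pi$ in Section 6 converge as $z\uparrow z_c$, and are dominated by the majorants used there at $z_c$. Hence $\lambda(z_c)=\lim(1-1/\chi)=1$, and Lemma 4.1 gives

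$$\gamma_{z_c}=G_\circ+\Sigma+\Sigma*G_\circ.\tag{4.6}$$

This proves part 4, with $\rho_c:=\gamma_{z_c}(0)$. For part 3 we use [BKM, Lemma 7.3]: there is $a_d>0$ with

$$G_\circ(x)=a_d|x|^{2-d}+O(|x|^{-d-2}).\tag{4.7}$$

In $\int\Sigma(y)G_\circ(x-y)\,dy$, the region $|x-y|\le\delta|x|$ contributes $O(\delta^2|x|^{2-d})$. Dominated convergence applies elsewhere. Thus $|x|^{d-2}\gamma_{z_c}(x)\to a_d(1+\int\Sigma)>0$. ∎

## 5. Proof of Theorem 1.1

All weights in this section are taken at $z_c$. Put $c_k=\mu^{(k)}_{0,0}[w_0]$.

### 5.1. Long Cycles at the Critical Point.

**Lemma 5.1.** *$\limsup_{k\to\infty}c_k^{1/k}\ge1$.*

*Proof.* Constants in this proof may depend on $v$. By (4.3), the paths from $0$ with at most $n$ legs have total weight at most $Cn$. By (4.6), $G_0\ge cg$, so $\int_{|x|\le r}G_0\ge cr^2$ for large $r$.

Let $X$ be the set of $x$ with $|x|\le r$ for which paths with at least $\varepsilon r^2$ legs carry at least half of $G_0(x)$. For small fixed $\varepsilon$ and large $r$, it follows that $\int_XG_0\ge1$.

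Fix $x\in X$ and a path $\omega'$ from $x$ to $0$ with $n=\lceil r^{2/3}\rceil$ legs. For any path $\omega$ from $0$ to $x$, (3.6) and Lemma 3.1(1) give

$$w_0(\omega\cup\omega')\ge w_0(\omega)\,e^{-Cn^2-V_{\omega'}(\omega)}.$$

By the marking rule, (3.1) and (3.5),

$$\sum_k\mu^{(k)}_{0,x}[w_0V_{\omega'}]\le Cn\,g(x).$$

Here the first and last legs are handled by $V\le\sup v$, and the other legs by $\mathbb M[V(\cdot,h)\theta]\le C\alpha$.

Apply Jensen's inequality over the paths with at least $\varepsilon r^2$ legs, and integrate over $\omega'$ and $x$. Since $\varphi_n(x)\ge e^{-Cr^{4/3}}$, we obtain $\sum_{k\ge\varepsilon r^2}c_k\ge e^{-Cr^{4/3}}$. This excludes exponential decay. ∎

### 5.2. The Two Sides of the Transition.

The expected particle density in $\Lambda$ is $|\Lambda|^{-1}\int_\Lambda G_{U_\Lambda}(x,x)\,dx$. For $z\le z_c$ it converges boundedly to $\gamma_z(0)$. By (4.5) and (3.11),

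$$0\le\rho_c-\gamma_{z_ce^{-\delta}}(0)\le2\delta\sum_kkc_k\le C\delta.$$

Integrating gives the first inequality in (1.1), and shows that $\rho_c$ is the left derivative of $P$ at $t_c$.

For the second inequality we insert long cycles at density $\varepsilon$. Fix $k$ and put $n=\lfloor\varepsilon|\Lambda|/k\rfloor$. Let $\mathrm E_U$ denote expectation in the ensemble with partition function $\Xi_U$. Let $N$ be the number of legs and $N_k$ the number of cycles with $k$ legs. Singling out $n$ such cycles, with union $\eta$, gives

$$\mathrm E_{U_\Lambda}\Big[\binom{N_k}ne^{\delta N}\Big]=\frac{e^{\delta nk}}{n!\,k^n}\int w_{U_\Lambda}(\eta)\,\mathrm E_{U_\Lambda+V_\eta}[e^{\delta N}]\prod_{i=1}^ndx_i\,\mu^{(k)}_{x_i,x_i}(d\eta^i).\tag{5.1}$$

Since $\partial_t\log b_U(f)=\mathrm E_{U+V_f}N-\mathrm E_UN$, Jensen's inequality and (3.15) give

$$\log\mathrm E_{U_\Lambda+V_\eta}[e^{\delta N}]\ge\delta\,\mathrm E_{U_\Lambda}N-C\alpha\delta nk.$$

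By (3.6) and (3.12),

$$\log w_{U_\Lambda}(\eta)\ge\sum_i\log w_{U_\Lambda}(\eta^i)-\sum_{i<j}\ \sum_{h\in\eta^i,\,f\in\eta^j}(V_h+D_{V_h})(f).\tag{5.2}$$

Restrict each cycle to a ball around its starting point, large enough to retain half of the weight $c_k$. Restrict the starting points to a cube $\Lambda'$ with $|\Lambda'|/|\Lambda|\to1$ and $\operatorname{dist}(\Lambda',\Lambda^c)\to\infty$. For large $\Lambda$, we then have $w_{U_\Lambda}(\eta^i)\ge w_0(\eta^i)/2$.

Under the normalized product of the weights $w_0(\eta^i)$, the starting points are independent and uniform in $\Lambda'$, independently of the shapes. By Lemma 3.1(3), each term of the last sum in (5.2) has mean at most $(\alpha+C\alpha^2)/|\Lambda'|$.

Apply Jensen's inequality in (5.1), and use $n!\le n^n$ and $\binom{N_k}n\le2^{N/k}$. As $\Lambda\uparrow\mathbb R^d$, we get

$$P\Big(t_c+\delta+\frac{\log2}k\Big)-P(t_c)\ge\rho_c\delta+(1-C\alpha)\delta\varepsilon-\frac{\alpha+C\alpha^2}2\varepsilon^2+\frac\varepsilon k\log\frac{c_k}{4\varepsilon}.$$

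Let $k\to\infty$ along a sequence given by Lemma 5.1, and take $\varepsilon=\delta/\alpha$. This proves (1.1).

The Legendre transform gives $\mathfrak f(\rho_c)=t_c\rho_c-P(t_c)$ and (1.2). For small $\alpha$, the two quadratic coefficients in each of (1.1) and (1.2) are incompatible with a second derivative. ∎

## 6. Proof of Lemma 4.1: Lace Expansion

### 6.1. The Expansion.

Let $\eta$ and $\eta'=(\eta'',f)$ be consecutive paths, where $f$ is the last leg of $\eta'$. Put

$$\Delta(\eta,\eta')=w_{V_\eta}(\eta'')\,\big(a_{V_\eta+V_{\eta''}}-a_{V_{\eta''}}\big)(f).$$

By (3.10), the kernel $\tilde G_{V_\eta}$, started at the end of $\eta$, equals $\tilde G_0$ plus the integral over $\eta'$ of $\Delta(\eta,\eta')\tilde G_{V_{\eta'}}$.

Split off the first leg $\eta^0$ in $\tilde G_0$ and iterate this identity. We obtain $\tilde G_0=\delta_0+\sum_{N\ge0}\Pi^{(N)}*\tilde G_0$. Here $\Pi^{(N)}$ is the density of the endpoint of $\eta^0\eta^1\cdots\eta^N$, started at $0$, under the weight

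$$a_0(\eta^0)\prod_{i=1}^N\Delta(\eta^{i-1},\eta^i).$$

By Lemma 3.1(1), $|\Pi^{(0)}-z\varphi|\le C\alpha\varphi$. We show that, even with absolute values inside the integral,

$$|\Pi^{(N)}|\le(C\alpha^{1/6})^Ng^3,\qquad N\ge1.\tag{6.1}$$

Since $\tilde G_U\le C\tilde g$, this also shows that the remainder of the iteration tends to zero.

Let $f_i$ be the last leg of $\eta^i$. By (3.14) and (3.4), the difference in $\Delta(\eta^{i-1},\eta^i)$ is bounded by the sum over $h_{i-1}\in\eta^{i-1}$ of

$$C\,\big(\alpha+\bar V(f_i,h_{i-1})\big)\,\theta(f_i)\theta(h_{i-1})\,g\big(f_i(0)-h_{i-1}(0)\big)^2.$$

Mark all the $f_i$ and $h_i$ and apply the marking rule. Fix which marked legs coincide and which are adjacent. Fix also the unit cube containing each of their distinct endpoints, and bound the factors $g$ and the bridge masses $\varphi$ by their suprema over these cubes. What remains is an expectation in which the endpoints, other than the first and last, are independent and uniform in their cubes. Given the endpoints, the legs are independent bridges.

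Under this law, $f_i(s)-h_{i-1}(s)$ has a uniformly bounded density:

- For $s\in[\frac14,\frac34]$, this comes from the Gaussian fluctuation of the bridges.
- For $s<\frac14$, the uniform variable $f_i(0)$ enters with coefficient $1-s$ or $1-2s$.
- For $s>\frac34$, the uniform variable $h_{i-1}(1)$ enters with coefficient $-s$ or $1-2s$.

So $(\alpha+\bar V(f_i,h_{i-1}))^2$ has mean at most $C\alpha$. These variables are independent for $i=1,4,7,\dots$. Cauchy–Schwarz therefore yields a factor $C^N\alpha^{N/6}$. The moments of $\theta$ are absorbed by the Gaussian bridge masses, leaving a kernel $Cp$ for each marked leg.

Since $p*\tilde g\le Cg$, we may now shrink $f_i$ and $h_i$ to points $x_i$ and $y_i$, with $x_0=y_0=0$ and $x_N=x$. It remains to integrate

$$g(x_N-x_{N-1})\prod_{i=1}^Ng(x_i-y_{i-1})^2\prod_{i=1}^{N-1}g(y_i-x_{i-1})g(x_i-y_i).$$

Integrating each $y_i$ by (3.2) leaves at most

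$$C^Ng(x_1)^2g(x_N-x_{N-1})\prod_{i=1}^{N-1}g(x_{i+1}-x_{i-1})g(x_{i+1}-x_i).$$

Integrating $x_1$ by (3.2) reproduces this expression with $N-1$ in place of $N$, at the cost of a constant. For $N=1$ it is a multiple of $g(x)^3$. This proves (6.1).

### 6.2. Deconvolution.

Put $\varrho=\Pi-\lambda\varphi$. This function is radial and has integral zero. Since $3(d-2)\ge d+4$, it satisfies $|\varrho(x)|\le C\alpha^{1/6}\langle x\rangle^{-d-4}$. By Newton's theorem,

$$\int\varrho(y)|x-y|^{2-d}\,dy=\int_{|y|>|x|}\varrho(y)\big(|y|^{2-d}-|x|^{2-d}\big)\,dy.$$

With (4.7), this gives $|\varrho*S_1|\le C\alpha^{1/6}\langle x\rangle^{-d-2}$.

We have $S_\lambda=S_1*(\delta_0-(1-\lambda)\varphi*S_\lambda)$ and $\sup_{k\ge1}\|\varphi_k\|<\infty$. Hence $T=\varrho*S_\lambda$ satisfies $\|T\|\le C\alpha^{1/6}$, uniformly in $\lambda\in[0,1]$.

Now $(\delta_0-\lambda\varphi)*(\delta_0-T)=\delta_0-\Pi$. So $Y=(\delta_0-T)*\tilde G_0$ solves $Y=\delta_0+\lambda\varphi*Y$. As $|Y-\delta_0|\le Cg$, iteration gives $Y=S_\lambda$. The lemma follows with $\Sigma=\sum_{n\ge1}T^{*n}$. ∎

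## 7. Proof of Lemma 4.2: Comparison of Fields

Assume (B$_K$) and $z\in[\frac12,2]$. By (4.2), $\lambda\ge\frac13$. Lemma 4.1 then gives

$$G_0(x)\ge cg(x)\qquad\text{if }\langle x\rangle^2\le\chi.\tag{7.1}$$

Put $\sigma=\varphi+\chi^{-1}\varphi*G_\circ$ and $\sigma_y=\sigma(\cdot-y)$. Since $S_\lambda*\sigma=G_\circ$, Lemma 4.1 and (B$_K$) give

$$\tfrac12G_\circ\le\tilde G_0*\sigma\le2G_\circ,\qquad\tilde G_U\sigma_y\le Cg_y\quad\text{for all }U.\tag{7.2}$$

### 7.1. A Capacity, and the Effect of the Past.

For a field $A$, put $k_A(u)=\mathbb E_u[\kappa_A(f)]$ and $\ell_A=p*k_A$. A function $\tau$ is *admissible at $x$* if

$$0\le\tau\le g_xk_A\qquad\text{and}\qquad g*\tau\le g_x.$$

Evaluating the second condition far away shows that $\int\tau\le1$. Define

$$W_A(x,y)=\sup\{(g*\tau)(y)\colon\tau\text{ admissible at }x\},\qquad W_A(x)=W_A(x,x).$$

These quantities increase with $A$, and $W_A(x,y)\le g(x-y)$.

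To pass between the two ends of a leg, we use

$$g_y(f(1))\le Cg_y(f(0))+\theta(f)^4p_y(f(0))^2,\qquad g_y(f(0))\le Cg_y(f(1))+\theta(f)p_y(f(0)).\tag{7.3}$$

In each inequality, either the first term suffices, or the leg is so long that the second term is at least $1$.

**Lemma 7.1.**

1. *$W_A(\cdot,y)$ is excessive, $W_A(\cdot)$ is tempered, and $g(x-y)\max\{W_A(x),W_A(y)\}\le W_A(x,y)$.*
2. *$\ell_A\le CW_A$.*
3. *If $G^A_U(k_Ag_y)(x)\le Lg_y(x)$ for all $y$, then*
$$\int G^A_U(x,u)\,\mathbb E_u\big[\kappa_A(f)\{g_y(f(0))+g_y(f(1))\}\big]\,du\le C(1+L)\,W_A(x,y).$$

*Proof.* If $\tau$ is admissible at $x'$, then $g(x-x')\tau$ is admissible at $x$, by (3.1). Hence

$$g(x-x')g(y-y')W_A(x',y')\le W_A(x,y).$$

This gives the last two claims of part 1. It also lets us choose nearly optimal admissible functions $\tau^{x'}$ that are constant in $x'$ on small cubes. If $\nu[g_y]\le g_y(x)$ for all $y$, then $\int\tau^{x'}\nu(dx')$ is admissible at $x$. So $W_A(\cdot,y)$ is excessive.

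For part 2, note that $ck_Ap_x/g_x$ is admissible at $x$.

For part 3, the function $G^A_U(x,\cdot)k_A/(K+L)$ is admissible at $x$, which handles the term with $f(0)$. By (7.3) and Lemma 8.1, the other term adds at most $Cg(x-y)\ell_A(y)\le CW_A(x,y)$. ∎

**Lemma 7.2.** *Let $\Psi$ be the convolution of $g$ with a measure. Let $F\ge0$ satisfy $p*F\le\Psi$, and $G_UF\le\Psi$ for all $U$. Then, for every finite family $\omega$ of legs,*

$$|G_{V_\omega}F(x)-G_0F(x)|\le C\sum_{h\in\omega}(e_1+e_2+e_3),$$

*where*

$$e_1=\alpha\theta(h)g(x-h(0))\Psi(h(0)),\qquad e_2=\Psi(x)\,\mathbb E_x[\bar V(f,h)\theta(f)],$$

$$e_3=\int\tilde g(x,du)\,\mathbb E_u[\bar V(f,h)F(f(1))].$$

*If also $F\le\Psi$, then $e_3$ may be omitted.*

*Proof.* Add the legs of $\omega$ one at a time. By (3.10) and (3.14), the leg $h$ causes a change of at most

$$C\int\tilde g(x,du)\,\mathbb E_u\Big[\big(\bar V(f,h)+\alpha\theta(f)\theta(h)g(u-h(0))^2\big)(F+\Psi)(f(1))\Big].$$

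By (3.2), the terms with the explicit factor $\alpha$ are at most $Ce_1$. In the term with $\bar V\Psi$, the atom of $\tilde g$ gives $Ce_2$, and the rest gives $Ce_1$ by (3.5). The remaining term is $e_3$. ∎

### 7.2. The Main Step.

For $m\in(0,1]$, let $L(m)$ be the least $L$ such that

$$\text{(a)}\ \ \tilde G^A_U(k_Ag_y)(x)\le Lg_y(x),\qquad\qquad\text{(b)}\ \ \tilde G^A_U(W_Ag_y)(x)\le LW_A(x,y)$$

for all $x,y$, all fields $U$, and all fields $A$ with density at least $m$. Inequality (a) controls where the path is killed. Inequality (b) controls its exposure to $W_A$ before that. Constants written $C_L$ may also depend on $L$.

**Proposition 7.3.** *Suppose that $L(m)\le L$, and that $\alpha$ is small in terms of $L$. Then $L(m)\le C+C_L\sqrt\alpha$.*

*Moreover, let $A$ have density at least $m$. If $F\ge0$ and $\tilde G^A_UF\le\Psi$ for all $U$, with $\Psi$ excessive, then*

$$\tilde G^A_UF\le\tilde G^A_0F+C_L\alpha\Psi\qquad\text{for all }U.\tag{7.4}$$

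*Proof.* Throughout, $A$ has density at least $m$.

**Step 1: Depletion is bounded by capacity.** Put $\bar q_A=\int_0^1p*q_A(s,\cdot)\,ds$. We show that

$$\bar q_A\le C_L\alpha W_A.\tag{7.5}$$

Integration over starting points gives

$$(\mathbb M+\mathbb M^\circ)[D_A\theta^np_x(f(0))]\le C_n\bar q_A(x),\qquad\mathbb E_u[D_A(B_2)F(B_2(1))]\le C\bar q_A(u)F(u)\tag{7.6}$$

for tempered $F$. These two bounds hold for any field in place of $A$. The number $N=\sup\bar q_A/W_A$ is finite, because $\bar q_A\le C\alpha$ and $W_A\ge c\ell_A\ge cm$.

In the definition of $q_A$, subtract (3.8) from (3.9). The marked leg $\omega_j$ carries a factor of at most $2\kappa_A$ or $2D_A$.

For $j\in\{1,2,|\omega|\}$, the marked leg is $\omega_1$ or a neighbour of it on the cycle. Apply the marking rule and integrate out all legs but $\omega_j$. Its law is then dominated by $C(\mathbb M+\mathbb M^\circ)$, even with powers of $\theta$ on the neighbouring leg. By Lemma 8.1 and (7.6), these terms contribute at most $C\alpha(\ell_A+\bar q_A)$ to $\bar q_A$.

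For $3\le j<|\omega|$, fix $h=\omega_1$ and bound the stretch after $\omega_j$ by $Kg_{h(0)}$. By (a) and Lemma 7.1(3), the terms with $\kappa_A$ sum to at most $C_LW_A(h(1),h(0))$. In the terms with $D_A$, bound the weight of $\omega_{j-1}$ by $2$. By (7.6) and (b), they sum to at most

$$C\tilde G^A_{U+V_h}(\bar q_Ag_{h(0)})(h(1))\le C_LN\,W_A(h(1),h(0)).$$

Now $W_A(h(1),h(0))\le C\theta(h)W_A(h(0))$, and integrating $h$ against $v(x-h(s))$ produces a factor $\alpha$. Altogether $N\le C_L\alpha(1+N)$, which proves (7.5).

**Step 2: Proof of (7.4).** For any field $U$, the triangle inequality gives $q_U\le q_{U+m}+q_m$. Hence $\bar q_U\le C_L\alpha W_{U+A}$, by (7.5).

Apply (3.9) with $(0,U)$ in place of $(U,A)$, and multiply by $e^{-A(\omega)}$. The leading term gives at most $\tilde G^A_0F$. The term $j=1$ gives at most $C\alpha\Psi$, by Lemma 3.1(1). By (7.6), the other terms give at most

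$$C\tilde G_0^{U+A}(\bar q_U\Psi)\le C_L\alpha\,\tilde G_0^{U+A}(W_{U+A}\Psi).$$

By (b), the measure $\nu(du)=\tilde G_0^{U+A}(x,du)W_{U+A}(u)$ satisfies $\nu[g_y]\le Lg_y(x)$ for all $y$. So $\nu[\Psi]\le L\Psi(x)$, which proves (7.4).

By (7.4), it remains to prove (a) and (b) for $U=0$, with constant $C+C_L\sqrt\alpha$.

**Step 3: Inequality (a) for $U=0$.** Let $\int^\dagger$ denote integration over paths $\omega=(\omega^-,f')$ from $x$, with weight $w_0(\omega^-)e^{-A(\omega^-)}\kappa_A(f')$. The left side of (a) is $\int^\dagger g_y(f'(0))$. By (3.8),

$$\tilde G_0\sigma_y(x)\ge\int^\dagger a_{V_{\omega^-}}(f')\ \tilde G_{V_\omega}\sigma_y(f'(1)).$$

We have $a_{V_{\omega^-}}(f')\ge\frac13\big(1-\sum_{h\in\omega^-}\bar V(f',h)\big)$. Apply Lemma 7.2 at the point $f'(1)$, with $F=\sigma_y$ and $\Psi=Cg_y$. Together with (7.2) and (7.3), this gives

$$\int^\dagger g_y(f'(0))\le Cg_y(x)+C\int^\dagger\sum_{h\in\omega}e_1+C\int^\dagger\Big[\sum_{h\in\omega}e_2+g_y(f'(1))\sum_{h\in\omega^-}\bar V(f',h)\Big].$$

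Consider $e_1$. Suppose that at least one leg separates $h$ from $f'$. By Lemma 7.1(3), integrating $g(f'(1)-h(0))$ over everything after $h$ gives at most $C_LW_A(h(1),h(0))$. These terms therefore total at most $C_L\alpha\tilde G^A_0(W_Ag_y)(x)$.

If $h$ equals or immediately precedes $f'$, integrate the last two legs freely. By Lemma 8.1, these terms total at most $C\alpha\tilde G^A_0(\ell_Ag_y)(x)$, plus $C\alpha g_y(x)$ for paths with one leg.

Now consider the last integral. If $h$ is the first leg, drop $\kappa_A$ and use the marking rule and Lemma 8.2(1), obtaining $Cg_y(x)$. Otherwise, cut the path one leg before $h$ and apply the marking rule to the later part. Lemma 8.2(2) with $i=2$ gives $C\sqrt\alpha\,\tilde G^A_0(\ell_Ag_y)(x)$.

Since $\ell_A\le CW_A$, inequality (b) bounds the total by $(C+C_L\sqrt\alpha)g_y(x)$. In particular, Lemma 7.1(3) now holds for $U=0$ with a constant independent of $L$.

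**Step 4: Inequality (b) for $U=0$.** The empty path contributes $W_A(x)g_y(x)\le W_A(x,y)$. Choose $\tau^{x'}$ admissible at $x'$ with $(g*\tau^{x'})(x')\ge\frac12W_A(x')$. We must bound

$$\iint G^A_0(x,x')\,g_y(x')\,g(x'-u)\,\tau^{x'}(u)\,du\,dx'.$$

We split the integral into three ranges of $r=\langle u-x'\rangle$.

*Range $r>\langle x'-y\rangle$.* Here $g(x'-u)\le Cg_y(u)$. The contribution is at most

$$C\int g(x-x')g_y(x')W_A(x',y)\,dx'\le CW_A(x,y),$$

by (3.3) and excessiveness.

*Range $\sqrt\chi<r\le\langle x'-y\rangle$.* Here $g(x'-u)\le1/\chi$ and $g_y(x')\le Cg_y(u)$. The contribution is at most

$$C\chi^{-1}\int G_0(x,x')W_A(x',y)\,dx'\le CW_A(x,y),$$

by (B$_K$) and excessiveness.

*Range $r\le\min(\sqrt\chi,\langle x'-y\rangle)$.* Write $\tau$ for the restriction of $\tau^{x'}$ to this range. We continue the path until it meets $\tau$, within a time of order $r^2$, and compare with the weight of killed paths.

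For $n\ge1$ put $s_n=\sqrt{n/M}$ and $\tau_n=\tau1_{\{r\ge s_n\}}$. For a path $\omega$ ending at $x'$, let

$$Y(\omega)=\sum_{n\ge1}\int\mu^{(n)}_{x',u}[w_{V_\omega}]\,\tau_n(u)\,du.$$

By (3.11), $Y(\omega)\ge G_{V_\omega}\tau(x')-CM^{-1}(g*\tau)(x')$. Choose $M$ large, independently of $L$. By (7.1) and Lemma 7.2 at $x'$, with $F=\tau$ and $\Psi=Cg*\tau$,

$$(g*\tau)(x')\le CY(\omega)+C\sum_{h\in\omega}(e_1+e_2+e_3).\tag{7.7}$$

We integrate (7.7) over nonempty paths $\omega$ from $x$, against $w_0(\omega)e^{-A(\omega)}g_y(x')$.

*The main term.* For all $u$ and $U$,

$$g_y(x')\tau_n(u)\le Cs_n^{2-d}k_A(u)g_y(u),\qquad g_y(x')\,\tilde G_U\tau_n(u)\le Cs_n^{2-d}g_y(u).\tag{7.8}$$

The first bound follows from the support of $\tau_n$ and from $\tau\le g_{x'}k_A$.

For the second, it suffices to treat $g*\tau_n$ with $\tau_n\ne0$, in which case $g_y(x')\le s_n^{2-d}$. Also $g*\tau_n(u)\le Cs_n^{2-d}$: use $g*\tau\le g_{x'}$ if $\langle u-x'\rangle\ge s_n/2$, and $\int\tau\le1$ otherwise. Finally, the smaller of $g_y(x')$ and $g*\tau_n(u)\le g(u-x')$ is at most $Cg_y(u)$. This proves (7.8).

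For the continuation $\omega'$ in $Y(\omega)$, insert

$$1=e^{-A(\omega')}+\sum_ie^{-A(\omega'_{<i})}\kappa_A(\omega'_i).$$

In the first term use the first bound of (7.8). In the $i$-th summand use $\tau_n\le\tau_i$, and integrate the legs after $\omega'_i$ by the second bound.

By (3.6), what remains is a single path with weight $w_0$, together with the index $n$ or $i$ that locates the end of $\omega$ on it. Since $\sum_ns_n^{2-d}<\infty$ for $d\ge5$, the main term is at most

$$C\int G^A_0(x,u)\,\mathbb E_u\big[\kappa_A(f)\{g_y(f(0))+g_y(f(1))\}\big]\,du\le CW_A(x,y).$$

The last inequality is the conclusion of Step 3.

*The error $e_1$.* We have $\Psi(h(0))\le CW_A(x',h(0))$. Bound the stretch after $h$ by $C\tilde g$. By (3.2), the measure

$$\nu(dx')=\tilde g(h(1),dx')\,g(x'-h(0))\,g_y(x')$$

satisfies $\nu[g_{y'}]\le C\theta(h)g_y(h(0))g_{y'}(h(0))$ for all $y'$. By excessiveness,

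$$\nu[W_A(\cdot,h(0))]\le C\theta(h)\,(W_Ag_y)(h(0)).$$

So $e_1$ contributes at most $C\alpha\tilde G^A_0(W_Ag_y)(x)$.

*The error $e_2$.* We have $\Psi(x')\le CW_A(x')$. Cut the path before $h$, and apply the marking rule and Lemma 8.2(1) with $F=W_Ag_y$. The contribution is at most $C\sqrt\alpha\,\tilde G^A_0(W_Ag_y)(x)$.

*The error $e_3$.* Use $\tau\le g_{x'}k_A$ and integrate over $x'$. With $u=f(0)$, (3.1) and (3.2) give

$$\int\tilde g(h(1),dx')\,g_y(x')\,g(x'-f(1))\,\tilde g(x',du)\le C\theta(f)\,g_y(u)\,\tilde g(h(1),du).$$

The factor $k_A(f(1))$ is the mean of $\kappa_A$ on the leg after $f$. So Lemma 8.2(2) applies with $j'=j-1$, taking $i=1$ if $h$ is the first leg and $i=2$ otherwise. The contribution is at most

$$C\ell_A(x)g_y(x)+C\sqrt\alpha\,\tilde G^A_0(\ell_Ag_y)(x).$$

By Lemma 7.1 and (b), all the terms together are at most $(C+C_L\sqrt\alpha)W_A(x,y)$. ∎

### 7.3. Proof of Lemma 4.2.

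For $m=1$, the weights are at most $(2/e)^{|\omega|}$. Hence $\tilde G^A_UF\le CF$ for tempered $F$, and $L(1)\le C$. Choose $L_0\ge1$ to be at least this bound and at least twice the constant $C$ in Proposition 7.3. Put $\varepsilon=1/(8L_0)$.

Suppose that $L(m)\le L_0$. Let $A$ have density at least $(1-\varepsilon)m$, and put $A'=A+\varepsilon m$. Then $k_{A'}\ge m/2$, so (a) gives $\tilde G^{A'}_Ug_y\le(2L_0/m)g_y$. Also $k_A\le k_{A'}\le2k_A$, so $W_A\le W_{A'}\le2W_A$.

Lemma 4.3 with $\delta=e^{\varepsilon m}-1$ now gives $L((1-\varepsilon)m)\le4L_0$. For small $\alpha$, Proposition 7.3 improves this to $L_0$. By induction, $L(m)\le L_0$ for all $m\in(0,1]$.

Inequality (4.3) follows from (a), by taking $A=m$ and $U=0$ and letting $y\to\infty$.

Finally, apply (7.4) with $A=m$ and let $m\downarrow0$. The choice $F=\varphi(\cdot-y)$, $\Psi=Cg_y$, together with (4.4) and (7.2), gives

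$$G_U(x,y)\le4G_\circ(x-y)+C\alpha g(x-y).$$

The choice $F=g_y$, $\Psi=K\chi g_y$ gives

$$\tilde G_Ug_y\le(C_d+C\alpha)\chi g_y,$$

where $C_d$ depends only on $d$. Here we used (7.2) and the fact that $g/(\chi\sigma)$ is bounded in terms of $d$. For small $\alpha$, this is (B$_{K_0}$) with $K_0$ independent of $K$. ∎

## 8. Technical Estimates

This section concerns free Brownian motion only. Partition $\mathbb R^d$ into unit cubes $Q$, which we identify with their centres. For a field $A$, let $A_Q$ be the field whose density is that of $A$ restricted to $Q$. Then $\kappa_A\le\sum_Q\kappa_{A_Q}$. Put

$$\kappa_Q=\mathbb M[\kappa_{A_Q}],\qquad\Theta_Q(f)=e^{\max_s|f(s)-Q|}.$$

**Lemma 8.1.** *For every field $A$ and every $n$,*

$$\mathbb M[\kappa_{A_Q}\Theta_Q^n]\le C_n\kappa_Q,\qquad\sum_Qp(x-Q)\kappa_Q\le C\ell_A(x),\tag{8.1}$$

$$(\mathbb M+\mathbb M^\circ)\big[\kappa_A(f)\theta(f)^np_x(f(0))\big]\le C_n\ell_A(x).\tag{8.2}$$

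*Proof.* By monotone convergence, we may assume that the density of $A$ is bounded. Place Poisson points along the leg, at the rate given by the density of $A_Q$. Then $\kappa_{A_Q}$ is the probability of at least one point.

By the strong Markov property, the leg after the first point is a Brownian motion started in $Q$. Since $\mathbb M$ is reversible, so is the leg before the last point, run backwards. These two parts cover the leg, which proves the first bound.

By Markov's inequality, half of $\kappa_Q$ comes from legs starting within a fixed distance $M$ of $Q$. So $\kappa_Q\le2\int_{|u-Q|\le M}k_A(u)\,du$, which proves the second bound. Summing over $Q$ gives (8.2) for $\mathbb M$.

For $\mathbb M^\circ$, bound $\kappa_{A_Q}$ by the sum of the probabilities of a point in each half of $[0,1]$. Under $\mathbb M^\circ$, either half of the leg has a bounded density with respect to its law under $\mathbb M$. Given that half, the other is a bridge between its endpoints. So the first bound of (8.1) also holds with $\mathbb M^\circ$ on the left, and (8.2) follows. ∎

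**Lemma 8.2.** *Let $F$ be tempered, and put $X_{i,j}=\bar V(B_i,B_j)\,\theta(B_j)\,F(B_j(0))$.*

1. *$\sum_{j\ge2}\mathbb E_x[X_{1,j}]\le C\sqrt\alpha\,F(x)$.*
2. *For every field $A$ and $i\in\{1,2\}$,*
$$\sum_{j\ge2}\ \sum_{j'>i,\ |j'-j|\le1}\mathbb E_x\big[X_{i,j'}\,\kappa_A(B_j)\big]\le C\alpha^{(i-1)/2}\,\ell_A(x)F(x).$$

*Proof.* By (3.4), $X_{1,j}$ is at most $CF(x)\bar V(B_1,B_j)$ times fixed powers of $\theta(B_1)$ and $\theta(B_j)$. Also $\mathbb E_x[V(B_1,B_j)]\le C\alpha j^{-d/2}$. Part 1 follows by Cauchy–Schwarz, because $d/4>1$.

For part 2 with $i=1$, bound $\bar V$ by the square of the right side of (3.4), and integrate out all legs but $B_j$. The sum over $j\ge2$ is then at most $CF(x)\,\mathbb M[\kappa_A\theta^np_x(f(0))]$ for a fixed $n$. Now use (8.2).

For $i=2$, the point $B_2(0)$ has density at most $Cp_x^2$. Use $\kappa_A\le\sum_Q\kappa_{A_Q}$. Let $\mathbb Q$ be the probability measure obtained by giving $B_2(0)$ Lebesgue measure and weighting by $\kappa_{A_Q}(B_j)/\kappa_Q$. On the event $\bar V(B_2,B_{j'})>0$,

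$$p_x(B_2(0))^2\,\theta(B_{j'})\,F(B_{j'}(0))\le C\,p(x-Q)\,F(x)\,\Theta,$$

where $\Theta$ is a fixed power of $\theta(B_2)\theta(B_{j'})\Theta_Q(B_j)$. By (8.1), $\mathbb Q[\Theta^2]\le C$.

Split $\kappa_{A_Q}(B_j)$ over the two halves of the leg, as before. Given the path on one half, all increments outside that half are free. The difference $B_{j'}(s)-B_2(s)$ is an increment over a time $j'-2\ge1$, of which at least half lies outside. Hence $\mathbb Q[V(B_2,B_{j'})]\le C\alpha j^{-d/2}$.

By Cauchy–Schwarz, the term with indices $Q,j,j'$ is at most $C\sqrt\alpha\,j^{-d/4}\,p(x-Q)\kappa_QF(x)$. Summing, and using (8.1), completes the proof. ∎
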